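\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{iconj}{Conjecture}[section]
\newtheorem{ithm}[iconj]{Theorem}
\newtheorem{icor}[iconj]{Corollary}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{irem}[iconj]{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}

\title{Bounded Negativity for Curves of Bounded Gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that on every smooth complex projective surface the self-intersection of a reduced curve is bounded from below in terms of the gonalities of its components. The genus, the degree and the singularities of the curve are unrestricted. If the surface has no anticanonical section, the bound depends only on the gonality and on deformation invariants of the surface.
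\end{abstract}

\section{Introduction}

This paper concerns the following long-standing problem.

\begin{iconj}[Bounded Negativity Conjecture]\label{bnc}
On a smooth complex projective surface, the self-intersection numbers of reduced curves are bounded from below.
\end{iconj}

The general results known so far bound $C^2$ in terms of the geometric genus $g(C)$. For surfaces of nonnegative Kodaira dimension such bounds come from the work of Bogomolov and Miyaoka; see \cite{Bau1,Bau2,Miy}. Hao removed the hypothesis on the surface, and so proved the Weak Bounded Negativity Conjecture.

\begin{ithm}[Hao \cite{Hao}]\label{hao}
On a smooth complex projective surface $X$, reduced curves whose components have bounded geometric genus have self-intersection bounded from below. If $h^0(-K_X)=0$, then every integral curve $C\subset X$ satisfies
\[C^2\ge\min\{K_X^2+\chi(\OO_X)-3,\ K_X^2-3c_2(X)+2-2g(C)\}.\]
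\end{ithm}

Later work, such as \cite{GMMP,MR}, gives bounds on blow-ups which depend on the degree of the curve. Gonality appears in \cite{KSS}, in inequalities for curves which move.

We show that the genus in Theorem \ref{hao} can be replaced by the gonality, that is, the least degree of a map from the normalization of $C$ to $\PP^1$. Put
\[\tau(X)=b_1(X)+b_2(X)+t(X),\]
where $t(X)$ is the number of multiple fibres of the Iitaka fibration if $\kappa(X)=1$, and $t(X)=0$ otherwise.

\begin{ithm}\label{main}
Let $X$ be a smooth complex projective surface and $\gamma$ a positive integer. There is a constant $b(X,\gamma)$ such that
\[C^2\ge -b(X,\gamma)\]
for every reduced curve $C\subset X$ whose components have gonality at most $\gamma$. If $h^0(-K_X)=0$, the constant depends only on $\gamma$ and $\tau(X)$.
\end{ithm}

A curve of genus $g$ has gonality at most $(g+3)/2$, so this contains the Weak Bounded Negativity Conjecture. It also covers hyperelliptic and trigonal curves of all genera, and all covers of bounded degree of curves of bounded genus. The uniformity has the following consequences.

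\begin{icor}\label{coro}
(1) There is a constant $b(r,\gamma)$ which works in Theorem \ref{main} for every blow-up of $\PP^2$ at $r$ points, in any position and possibly infinitely near.

(2) For every $X$ and $\gamma$ there is $\varepsilon>0$ such that $A\cdot C\ge\varepsilon\mult_xC$ for all ample line bundles $A$, all $x\in X$ and all integral curves $C$ of gonality at most $\gamma$.
\end{icor}

\begin{irem}
We do not settle Conjecture \ref{bnc}. Theorem \ref{main} says that in any counterexample the gonality must tend to infinity. In characteristic $p$ the graphs of the powers of Frobenius on a curve of genus at least $2$ give a counterexample of constant gonality. Our proof is by contradiction, and we do not compute $b(X,\gamma)$.
\end{irem}

The proof is a descent on $\gamma$ which ends in Theorem \ref{hao}. A very negative curve $C$ has large genus, so a map $C\to\PP^1$ of small degree has many ramification points. The curve of pairs of points in a common fibre then meets the diagonal of $X\times X$ very often. We show that this forces it into a correspondence of bounded degree, and we divide by that correspondence to get a very negative curve of smaller gonality on another surface.

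Several ideas are borrowed. The divisors $K_X+aC$ with small $a$ are used by Miyaoka \cite{Miy}. The auxiliary divisor on $X\times X$ follows the method of Dyson and Vojta \cite{Voj}, and the height identities in Section 2.6 are Mumford's \cite{Mum}. Lemma \ref{height} is a form of Vojta's $1+\varepsilon$ inequality, for which see McQuillan \cite{McQ}, Yamanoi \cite{Yam} and the curvature proof in \cite{Cur}. We need it uniformly and with $\varepsilon=0$, so we include a proof, which uses a Thom form as in Thurston's construction of symplectic forms on fibrations. The passage to reduced curves comes from \cite{Bau1,Hao}.

\section{Integral curves}

As in \cite{Hao}, we distinguish two cases according to $h^0(-K_X)$.

\subsection{Surfaces with $h^0(-K_X)>0$}

\begin{lem}[\cite{Hao}]\label{anti}
If $D\in|-K_X|$, every integral curve $C$ with $C^2<-2$ is a component of $D$.
\end{lem}
\begin{proof}
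Adjunction gives $D\cdot C<0$.
\end{proof}

\subsection{Surfaces with $h^0(-K_X)=0$}

We work with sequences of objects and omit the index. Fix a nonprincipal ultrafilter on the index set. All assertions, including ``bounded'', $O(\cdot)$, $o(\cdot)$ and $\to\infty$, are meant along it. Thus a sequence of nonnegative numbers is either bounded or tends to infinity. A \emph{constant} does not depend on the index.

Suppose that $\tau(X)$ is bounded. Then $K_X^2$, $c_2(X)$, the irregularity $q(X)$ and the Picard number $\rho(X)$ are bounded. By the classification of surfaces, so are the Betti numbers modulo any prime, and the number of multiple fibres of any fibration of genus at most one.

Call a sequence of pairs $(X,C)$, with $C\subset X$ integral, \emph{bad} if $\tau(X)$ is bounded, $h^0(-K_X)=0$ and $C^2\to-\infty$. Our goal is the following statement.

\begin{thm}\label{descent}
If there is a bad sequence of constant gonality $\gamma$, then there is one of gonality at most $\gamma/2$.
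\end{thm}

For a bad sequence, let $\tilde C$ be the normalization of $C$, and write
\[g=g(\tilde C),\qquad N=-C^2,\qquad m=K_X\cdot C=N+2p_a(C)-2 .\]
By Theorem \ref{hao}, $g\to\infty$. Hence $m\ge N$, and $h^0(K_X+C)\ge g-q(X)\ge2$. Conversely, a curve with $C^2<-2$ and $g\ge q(X)+2$ forces $h^0(-K_X)=0$, since otherwise $-K_X-C$ would be effective by Lemma \ref{anti}.

\begin{lem}\label{genus}
For a bad sequence, $m\le 8g+O(1)$.
\end{lem}
\begin{proof}
Let $U=X\setminus C$, and let $\vol(U)$ be the volume of the log canonical class of a normal crossing compactification. A log minimal model $(Y,D)$ of it satisfies $\vol(U)=(K_Y+D)^2\le3e(Y\setminus D)$, by the logarithmic Miyaoka--Yau inequality \cite{Meg}. Each curve contracted on the way lies in the boundary, or is a rational curve meeting the boundary in at most one point. Hence $\vol(U)\le3e(U)$.

Blow up the singular points of $C$ other than nodes until the strict transform $C_1\subset X_1$ is nodal. Let $\mu_i$ be the multiplicities at the centres, and $n$ the number of nodes of $C_1$. Then
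\[\vol(U)\ge(K_{X_1}+C_1)^2=K_X^2+2m-N-\sum(\mu_i-1)^2 .\]
A double point which is not a node has a single tangent, so
\[e(U)\le c_2(X)+2g-2+n+\sum_{\mu_i\ge3}(\mu_i-1).\]
For $\mu\ge3$ we have $(\mu-1)^2+3(\mu-1)\le\frac{10}3\binom\mu2$. Therefore $2m-N\le6g+\frac{10}3(p_a-g)+O(1)$. Since $2p_a-2=m-N$, this says that $m+2N\le8g+O(1)$.
\end{proof}

Choose a rational number $0<a\le1/4$ such that $v=am$ exceeds a large constant. We allow $v\to\infty$. For $a\le t\le1$ we have $(K_X+tC)^2\ge K_X^2+tm>0$. As $K_X+C$ is effective, it follows that $K_X+aC$ is big.

\begin{lem}\label{adjoint}
There is a birational morphism $X\to X'$ to a smooth surface, not contracting $C$, such that $P=K_{X'}+aC$ is nef and its pull-back is the positive part of $K_X+aC$. Moreover
\[v\le P^2\le3v,\qquad m/2\le P\cdot C\le m,\qquad 0\le K_{X'}\cdot P\le3v.\]
\end{lem}
\begin{proof}
Run the $(K_X+aC)$-minimal model program. A curve other than $C$ on which this class is negative is a $(-1)$-curve, meeting $C$ in $\mu<1/a$ points. Contracting it raises $(K+aC)^2$ by at most $1$, and lowers $(K+aC)\cdot C$ by $\mu(1-a\mu)\le m/4v$. There are at most $\rho(X)\le v$ steps. Initially $(K+aC)\cdot C=m-aN\ge3m/4$, so this number stays at least $m/2$. Initially $(K+aC)^2=K_X^2+2v-a^2N$, which gives the bounds on $P^2$. Finally $K_{X'}\cdot P=P^2-aP\cdot C$.
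\end{proof}

We keep the letters $C$ and $P$ for the image of $C$ and for pull-backs of $P$, and write $\Omega=\Omega^1_{X'}$.

\begin{lem}\label{slope}
(1) The pull-back of $\Omega$ to $\tilde C$ is a subsheaf of an extension of two line bundles of degree at most $2m$.

(2) Let $\pi:\Sigma\to X'$ be a generically finite morphism from a smooth projective surface. If a line bundle $\LL$ maps nontrivially to $\operatorname{Sym}^j\pi^*\Omega$, then $7jP-\LL$ is pseudo-effective.
\end{lem}
\begin{proof}
(1) The pull-back is a subsheaf of that of $\Omega^1_X$. The latter maps onto $K_{\tilde C}(-R)$, with $0\le\deg R\le p_a(C)\le m/2+1$. The kernel has degree $m-(2g-2)+\deg R\le2m$.

(2) After a further generically finite cover, the symmetric form is a product of linear forms. So we may assume that $j=1$ and that $\LL$ is saturated. Put $Q=\deg\pi$ and $t=\LL\cdot P/Q$.

Restricting to the components of $\pi^*C$ and using (1) gives $\LL\cdot\pi^*C\le2mQ$. Hence $\LL\cdot\pi^*K_{X'}\ge Q(t-2v)$. Since $\LL$ is saturated, $\LL\cdot(\pi^*K_{X'}-\LL)\le Qc_2(X')\le Qv$. Thus $\LL^2\ge Q(t-3v)$. By Bogomolov's theorem \cite{Bog}, a line subsheaf of $\Omega^1_\Sigma$ is not big, so $t\le3v$. Now $(7P-\LL)\cdot P>0$ and $(7P-\LL)^2\ge Q(49v-13t-3v)>0$.
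\end{proof}

Call an integral curve \emph{moving} if it belongs to a positive-dimensional family. The next lemma divides the problem into two cases.

\begin{lem}\label{cases}
Let $(X,C)$ be bad and let $l\ge1$ be a constant integer. One of the following holds.

\textbf{Case I.} For every large constant $v$, all moving curves on $X'$ have $P$-degree at least $l$.

\textbf{Case II.} We have $l>2$, and there is a fibration $f:X\to B$, with fibre $F$ of bounded genus $h\ge2$, such that $k=C\cdot F=o(m)$. If $k\to\infty$ and $a=l/k$, then all moving curves on $X'$ have $P$-degree at least $l$.
\end{lem}
\begin{proof}
Take a constant $v>4l^2$, and call a moving curve small if its $P$-degree is less than $l$. For small curves $D,D'$ the Hodge index theorem gives $(D+D')^2<1$, so $D^2=D\cdot D'=0$. Hence small curves, if there are any, are fibres $F$ of a single fibration, and $P\cdot F=2h-2+ak<l$.

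Increasing $a$ adds an effective divisor to $P$, so it creates no new family of small curves. The fibre $F$ is not small once $2h-2+ak\ge l$. So we are in Case I unless $F$ exists and $k=o(m)$.

Suppose the latter, so that $ak\to0$ for constant $v$. Since $P$ is nef, $h\ne0$. If $h=1$, the canonical class of the relatively minimal model is a bounded multiple of $F$, and each of the boundedly many blow-ups adds at most $k$ to $K\cdot C$. This gives $m=O(k)$, which is false. So $h\ge2$ and $l>2$.
\end{proof}

For a moving curve $D$ we have $K_{X'}\cdot D\le P\cdot D$. So a point of multiplicity $\mu$ on it satisfies $\mu(\mu-1)\le2p_a(D)\le(P\cdot D)^2/v+P\cdot D+2$. Only countably many curves do not move. Therefore, given a constant $\varepsilon>0$, if $l$ and $v$ are large and all moving curves have $P$-degree at least $l$, then
\begin{equation}\label{sesh}
\mult_zD\le\varepsilon\,P\cdot D
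\end{equation}
for every curve $D\subset X'$, whenever $z$ is a very general point of $X'$ or of $C$.

\subsection{Covers and quotients}

\begin{lem}\label{cover}
Let $(X,C)$ be bad, and let $\pi:V\to X$ be a generically finite morphism of bounded degree with $\tau(V)$ bounded. If an integral curve $C_V\subset V$ maps onto $C$, then $(V,C_V)$ is bad.
\end{lem}
\begin{proof}
If $e$ is the coefficient of $C_V$ in $\pi^*C$, then $eC_V^2\le C_V\cdot\pi^*C\le-N$. Also $g(C_V)\to\infty$, so $h^0(-K_V)=0$.
\end{proof}

\begin{lem}\label{fibres}
Suppose $V$ carries a nef class $P$ such that $K_V\cdot P$ is bounded above and all moving curves have $P$-degree at least $1$. If $V$ rationally dominates $Y$, then $t(Y)$ is bounded.
\end{lem}
\begin{proof}
Let $\kappa(Y)=1$ and let $F$ be a fibre. The class $K_Y-(t(Y)/2-2)F$ is pseudo-effective by the canonical bundle formula. Pull it back to a blow-up of $V$ and intersect with $P$.
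\end{proof}

\begin{lem}\label{quotient}
Let $(V,C)$ be bad. Let $G$ be a group of bounded order of birational automorphisms of $V$, each mapping $C$ birationally to itself. Then there is a bad sequence $(Y,C_Y)$ with $C_Y$ birational to $C/G$.
\end{lem}
\begin{proof}
Apply Lemma \ref{adjoint} with $v$ constant, and let $V\to V'$ be the contraction. The multiplicities of $C$ are $O(\sqrt m)=o(1/a)$, so $(V,aC)$ is terminal. Take a smooth model $V''\to V$ on which $G$ acts regularly, with strict transform $C''$ of $C$. The negative part of the invariant class $K_{V''}+aC''$ has as its support the whole exceptional locus of $V''\to V'$. Hence $G$ acts regularly on $V'$. Blow up the $G$-orbits of the centres of $V\to V'$. The resulting sequence is still bad, so we may assume that $G$ acts regularly on $V$.

By the Smith inequality for elements of prime order, the curves $R_i$ fixed pointwise by nontrivial elements are bounded in number and in genus. They are smooth, and differ from $C$. By the Lefschetz formula, the number of isolated fixed points is bounded too. So the minimal resolution $Y$ of $V/G$ has bounded Betti numbers. Take $P$ for the new $V$ from Lemma \ref{cases} with $l=1$. Lemma \ref{fibres} then shows that $\tau(Y)$ is bounded. The curve $C_Y$ corresponding to $C/G$ has $C_Y^2\le C^2/|G|$, and in particular $K_Y\cdot C_Y>0$.

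It remains to prove $h^0(-K_Y)=0$. Let $R$ be the ramification divisor of $V\to V/G$. Since $K_{V/G}\cdot(C/G)\ge K_Y\cdot C_Y>0$, we have $R\cdot C\le m$. By Theorem \ref{hao} and adjunction, $K_V\cdot R_i$ is bounded above. Also $P\cdot R_i\le\max\{0,(K_V+aC)\cdot R_i\}$. So $P\cdot R$ is bounded. If $-K_Y$ were effective, then so would be $-K_Y-C_Y$, and hence $R-K_V-C$. But $P\cdot(R-K_V-C)\le O(1)-m/2<0$.
\end{proof}

\subsection{An auxiliary linear system}

From now on $(X,C)$ is bad, and $\varphi:\tilde C\to\PP^1$ has constant degree $\gamma$. For a component $\Gamma$ of $\tilde C\times_{\PP^1}\tilde C$ other than the diagonal, let $e(\Gamma)$ be its intersection number with the diagonal of $\tilde C\times\tilde C$. The sum of these numbers is the degree $2g-2+2\gamma$ of the ramification divisor of $\varphi$.

Call $\Gamma$ \emph{good} if $e(\Gamma)\ne o(m)$. By Lemma \ref{genus}, good components exist. Fix a constant rational number $0<\theta\le1$ with $e(\Gamma)\ge\theta m$ for all of them. They generate an equivalence relation, whose quotient gives a factorization
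\[\tilde C\longrightarrow C_0\longrightarrow\PP^1,\qquad d=\deg(\tilde C/C_0)\ge2.\]
We call the general fibres of $\tilde C\to C_0$ \emph{blocks}. The ramification divisor of $C_0\to\PP^1$ pulls back to a divisor of degree $\sum e(\Gamma)$, summed over the components outside the relation. So
\begin{equation}\label{g0}
g(C_0)=o(m).
\end{equation}
Any curve dominated by $C_0$ has gonality at most $\gamma/2$. \emph{To prove Theorem \ref{descent}, it suffices to find a bad sequence whose curve is dominated by $C_0$.}

Call a curve in $X'\times X'$ \emph{marked} if it is the image of a good component or of the diagonal of $\tilde C\times\tilde C$. Write $P_i=p_i^*P$, $M=P_1+P_2$, and
\[\delta=\frac{\theta}{4\gamma},\qquad c=\frac{\theta}{2\theta+4\gamma},\qquad L=\delta M .\]

\begin{lem}\label{aux}
There is a constant integer $l$ with the following property. Suppose that $v\ge l$ and that all moving curves have $P$-degree at least $l$. Then, for some $n$, there is a linear system in $|nL|$, with fixed divisor $nZ_0$, such that along every marked curve each member has multiplicity at least $cn$ and $Z_0$ has multiplicity at most $c/8$.
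\end{lem}
\begin{proof}
Take the sections of $nL$ which vanish to order $n$ along the diagonal $\Delta$, where $n$ is large and divisible. Their codimension is at most
\[\sum_{j<n}h^0(\mathcal E_j),\qquad\mathcal E_j=\operatorname{Sym}^j\Omega\otimes\OO(2n\delta P).\]
Let $A$ be a general curve in a high multiple of an ample class close to $P$. By Lemma \ref{slope}(2) and the Mehta--Ramanathan restriction theorem, $\mu_{\max}(\Omega|_A)\le7P\cdot A$. Hence $\mu_{\max}(\mathcal E_j|_A)\le9nP\cdot A$, and
\[h^0(\mathcal E_j)\le\sum_{i\ge0}h^0(\mathcal E_j(-iA)|_A)\le(j+1)\sum_{i\ge0}\max\{0,\,9nP\cdot A-iA^2+1\}.\]
So the codimension is at most $21n^4P^2$ for large $n$.

The volume of our graded system is therefore at least $L^4-504P^2$. This is positive, because $L^4=6\delta^4(P^2)^2$. By Fujita approximation on the blow-up of $\Delta$ \cite[11.4]{Laz}, we can choose $n$ so that the free part $nL'$ of the system, on a resolution, has $L'^4\ge L^4-600P^2$. Since $(L-Z_0)\cdot L^3\ge L'\cdot L^3\ge L'^4$, we get $Z_0\cdot L^3\le600P^2$. Now $M^3=3P_1^2P_2+3P_1P_2^2$. It follows that the restrictions of the class of $Z_0$ to $\{x\}\times X'$ and to $X'\times\{x\}$ have $P$-degree at most $200/\delta^3$.

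In particular $C\times X'$ has coefficient $O(1/m)$ in $Z_0$. Restrict the rest of $Z_0$ to $\{x\}\times X'$, for very general $x\in C$, and apply \eqref{sesh}. The multiplicity of $Z_0$ along a marked curve is at most $200\varepsilon/\delta^3+o(1)$. This is at most $c/8$ when $l$ is large.

Finally let $s$ be one of our sections. The claim is clear for the diagonal of $C$. Let $\Gamma$ be the normalization of a good component, and $\mu<n$ the multiplicity of $s$ along its image. The Taylor term of order $\mu$ is a nonzero section on $\Gamma$ of $\operatorname{Sym}^\mu(p_1^*\Omega\oplus p_2^*\Omega)\otimes\OO(nL)$. Its coefficients lie in $I_\Delta^{n-\mu}$, so it has at least $(n-\mu)e(\Gamma)$ zeros. By Lemmas \ref{adjoint} and \ref{slope}(1),
\[(n-\mu)\theta m\le2\gamma m(\mu+n\delta).\]
This gives $\mu\ge cn$.
\end{proof}

Fix this $l$, large enough that $\varepsilon\le1$ in \eqref{sesh}, and apply Lemma \ref{cases}. We call the divisors $Z=\frac1n\operatorname{div}(s)-Z_0$ the \emph{mobile members}. They have no common component, and have multiplicity at least $c/2$ along each marked curve.

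\subsection{Case I: no moving curves of small degree}

Here $v$ is a large constant, so $P^2$ is bounded. Degrees of curves are taken with respect to $P$. By the Hodge index theorem, $\|D\|^2=2(P\cdot D)^2/P^2-D^2$ defines a Euclidean norm on $N^1(X')_{\mathbb R}$, and $|D\cdot D'|\le\|D\|\,\|D'\|$. Nef classes of bounded degree have bounded norm. So do integral curves $D$ of bounded degree, because $D\ne C$ and thus $D^2\ge-2-K_{X'}\cdot D\ge-2-P\cdot D$.

\begin{lem}\label{curves}
A reduced curve of bounded degree on $X'$ has boundedly many components, all of bounded genus, and has an embedded resolution by boundedly many blow-ups.
\end{lem}
\begin{proof}
The arithmetic genus is bounded above, so it suffices to bound the number of components. Otherwise, unboundedly many components $D_i$ have degree less than $1/10$ and lie in one ball of radius $1/10$. As intersection numbers are integers, $D_i^2=D_i\cdot D_j\ge0$. By the Hodge index theorem all these numbers vanish, and the classes are proportional.

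Three or more disjoint connected curves with proportional classes are supports of fibres of a fibration \cite[Theorem 2.1]{Tot}. Here $K_{X'}\cdot D_i\le0$, so the fibration has genus at most one and boundedly many multiple fibres. Some $D_i$ is then a whole fibre, hence a moving curve of degree less than $1$. This is impossible in Case I.
\end{proof}

A \emph{bounded correspondence} is an irreducible surface $S\subset X'\times X'$ which dominates both factors and has $M^2\cdot S$ bounded. Equivalently, its two degrees are bounded and it carries $P$ to a nef class of bounded degree. Using the norm, we see that transposes and dominant components of composites of bounded correspondences are bounded. In the same way, a bounded correspondence carries an integral curve of bounded degree to a curve of bounded degree.

\begin{lem}\label{corr}
(1) Every marked curve lies in a bounded correspondence.

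(2) There is a constant $b_0$ such that any finite set of bounded correspondences, each containing a marked curve, has total degree at most $b_0$ over the first factor.

(3) Let $S$ be a bounded correspondence containing a marked curve, with normalization $S^\nu$. Then the ramification divisors $R_i=K_{S^\nu}-p_i^*K_{X'}$ have bounded $M$-degree.
\end{lem}
\begin{proof}
Let $\Gamma$ be marked. Consider any irreducible surface $S\supset\Gamma$, put $\nu=\mult_\Gamma S$, and assume
\begin{equation}\label{ratio}
M^2\cdot S=O(\nu).
\end{equation}
If $p_1(S)=C$, with very general fibre $S_x$, then \eqref{sesh} gives $M^2\cdot S\ge2(P\cdot C)(P\cdot S_x)\ge m\nu$. This contradicts \eqref{ratio}. By symmetry, $S$ dominates both factors.

We claim that every mobile member has multiplicity at least $c/2$ along $S$. Let $\Sigma\to S$ be a resolution, and let $E$ be the part dominating $\Gamma$ of the divisor defined by $I_\Gamma\OO_\Sigma$. Then $P_1\cdot E=\nu P_1\cdot\Gamma\ge\nu m/2$. Suppose that a section $s$ from Lemma \ref{aux} has multiplicity $\mu<cn$ along $S$. Its Taylor term of order $\mu$ in the second variable is a nonzero section on $\Sigma$ of $\operatorname{Sym}^\mu p_2^*\Omega\otimes\OO(nL)$. This section vanishes on $(cn-\mu)E$. By Lemma \ref{slope}(2), $nL+7\mu P_2-(cn-\mu)E$ is pseudo-effective. Intersecting with $P_1$ gives $(cn-\mu)\nu m=O(n\nu)$. So $\mu\ge(c-o(1))n$. Since $\mult_SZ_0\le c/8$, the claim follows.

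Take two general mobile members $Z_1,Z_2$. The effective cycle $Z_1\cdot Z_2$ has $M^2$-degree at most $L^2\cdot M^2$, which is bounded, and has multiplicity at least $c^2/4$ along $\Gamma$. So one of its components contains $\Gamma$ and satisfies \eqref{ratio}. By the claim, every such surface occurs in $Z_1\cdot Z_2$ with coefficient at least $c^2/4$. This proves (1) and (2).

For (3), let $Z'\equiv L$ be the sum of $Z_0$ and an average of many general mobile members. Its log canonical threshold $\lambda$ at the generic point of $S$ is at most $4/c$. The components of $\lambda Z'$ through $S$ have coefficients less than $1$, so $S$ is a log canonical centre of $(X'\times X',\lambda Z')$. By adjunction for log canonical centres \cite[Theorem 1.2]{FH}, the class $(K_{X'\times X'}+\lambda Z')|_{S^\nu}-K_{S^\nu}$ is the sum of an effective divisor and the push-forward of a nef divisor. Hence $R_1\cdot M\le(P_2+\lambda L)\cdot M\cdot S$, and likewise for $R_2$.
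\end{proof}

\begin{proof}[Proof of Theorem \ref{descent} in Case I]
We construct a cover of $X$ on which the correspondences become automorphisms.

\emph{Step 1: the cover.} Let $\mathbb L$ be an algebraic closure of $\CC(X)$, with a valuation extending $\operatorname{ord}_C$. Let $x\in X'(\mathbb L)$ be the generic point, and write $\bar y$ for the reduction of $y\in X'(\mathbb L)$. Thus $\bar x$ is a geometric generic point of $C$. Let $S(y,y')$ be the closure of $(y,y')$ in $X'\times X'$. Call a sequence $y$ a \emph{neighbour} if $S(x,y)$ is a bounded correspondence and $\bar y$ lies in the block of $\bar x$.

For any two neighbours, $S(y,y')$ is bounded. If $\bar y=\bar y'$, it contains the diagonal of $C$. By Lemma \ref{corr}(2), the set $\mathcal Y$ of neighbours has at most $db_0$ elements.

Call $y,y'\in\mathcal Y$ adjacent if $(\bar y,\bar y')$ lies on a marked curve. A correspondence is finite and flat over the generic point of $C$. So Lemma \ref{corr}(1) shows that if $y\in\mathcal Y$ and $(\bar y,z)$ lies on a marked curve, then $z$ is the reduction of a neighbour. Consequently $\mathcal Y$ maps onto the block of $\bar x$, and is connected under adjacency.

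Let $\mathbb F\subset\mathbb L$ be the compositum of the fields $\CC(y)$, $y\in\mathcal Y$. It has bounded degree over $\CC(x)$. Let $G$ be the group of automorphisms of $\mathbb F$ which permute $\mathcal Y$ and preserve the valuation ring. Its order is bounded.

An automorphism of $\mathbb L$ which preserves the valuation ring and takes $x$ to a neighbour permutes $\mathcal Y$. Such automorphisms include the decomposition group over $\CC(x)$. They also take $x$ to any given neighbour, since all extensions of a valuation to an algebraic closure are conjugate. Therefore a $G$-invariant element of the residue field of $\mathbb F$ is a function on $C$ which is constant on blocks. In other words, it lies in $\CC(C_0)$.

\emph{Step 2: the branch curve of $\mathbb F/\CC(x)$ has bounded degree.} Let $w$ be a valuation of $\mathbb F$ which is ramified over a curve $D\subset X'$. Suppose that $w$ is centred on a curve through $y$, and that $y'$ is adjacent to $y$. Then $w$ defines a prime divisor on $S(y,y')^\nu$. If this divisor is not in $R_1+R_2$, then $w$ is centred on a curve through $y'$ too, and $\CC(y,y')$ is unramified at $w$ over both $\CC(y)$ and $\CC(y')$.

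Since $\mathcal Y$ is connected, this cannot happen for all adjacent pairs. So, for some $y$, the centre of $w$ through $y$ is a component of one of the curves $p_1(R_1+R_2)$. By Lemmas \ref{corr}(3) and \ref{curves} there are boundedly many such components, all of bounded degree. The curve $D$ lies in the image of one of them under $S(y,x)$. This proves Step 2.

\emph{Step 3: a model with bounded $\tau$.} By Lemma \ref{curves}, boundedly many blow-ups of $X$ make the branch curve a normal crossing divisor. Normalize in $\mathbb F$ and resolve the resulting cyclic quotient singularities, which are bounded in number and type. We obtain $\pi:V\to X$ with $e(V)$ bounded. If $R$ is the ramification divisor over $X'$, then $R\cdot P$ and $K_V\cdot P$ are bounded. So $t(V)$ is bounded by Lemma \ref{fibres}.

Suppose $q(V)>j(j+1)$. Then a nonzero $1$-form vanishes to order $j$ at a very general point of $V$. Let $E$ be the exceptional curve over that point. As $\Omega^1_V$ embeds in the pull-back of $\Omega$ twisted by $R$, Lemma \ref{slope}(2) shows that $7P+R-jE$ is pseudo-effective. By \eqref{sesh} the class $P-E$ is nef, so $j\le(7P+R)\cdot P$. Hence $q(V)$ is bounded, and so are $b_2(V)$ and $\tau(V)$.

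Let $C_V\subset V$ be the centre of our valuation. By Lemma \ref{cover}, $(V,C_V)$ is bad. By Lemma \ref{quotient}, there is a bad sequence with curve birational to $C_V/G$. This curve is dominated by $C_0$, by Step 1.
\end{proof}

\subsection{Case II: a fibration of bounded genus}

Let $f:X\to B$, $h$ and $k$ be as in Lemma \ref{cases}. Put $\KK=\CC(B)$ and $H=m/k$, so that $H\to\infty$. Let $X_\eta$ be the generic fibre, and $x\in X_\eta(\bar\KK)$ a point with closure $C$.

The genera of the base and of the fibre and the Betti numbers of $X$ are bounded. So the fibrations $f$ lie in a family of finite type, as in the boundedness theorem of Parshin and Arakelov \cite{Ara}. The height of a $\bar\KK$-point with respect to a line bundle on a model is the degree of the bundle on the closure of the point, divided by the degree of the point. For varieties, morphisms and line bundles in a family of finite type, the $O(1)$ terms of Weil's height machine and of the comparison with N\'eron--Tate heights are uniform. This follows by spreading out and Noetherian induction. For example, $h_K(x)=H+O(1)$ for the canonical bundle $K$ of $X_\eta$.

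\begin{lem}\label{height}
We have $m\le2g+O(k)$. Consequently $N=O(k)$ and $k\to\infty$.
\end{lem}
\begin{proof}
Remove boundedly many points from $B$ to get a hyperbolic curve $B^\circ$ over which $f$ is smooth. Let $C^\circ\subset\tilde C$ be its preimage. Give $B^\circ$ and the fibres their hyperbolic metrics, and let $\sigma$ and $\omega$ be the Chern forms of $K_{B^\circ}$ and $K_{X/B}$. Then $\int_{C^\circ}\sigma=O(k)$. The metric on $K_{X/B}$ is semipositive and extends continuously to a stable model \cite{Wol}. Hence $\int_{C^\circ}\omega=m+O(k)$.

In local coordinates $(t,z)$, with $t$ on the base, let $\phi$ be the logarithm of the density of the fibre metric. Put
\[\alpha=-\phi_{t\bar z}/\phi_{z\bar z},\qquad A=\alpha_{\bar z},\qquad\chi=\phi_{t\bar t}-|\phi_{t\bar z}|^2/\phi_{z\bar z}.\]
Then $A$ is the harmonic Kodaira--Spencer form, and $(\Box+1)\chi=|A|^2$ on each fibre \cite{Sch}. Measure all tensors in the hyperbolic metrics. The Bers embedding and the Schwarz lemma bound $|A|$ by an absolute constant. By the maximum principle and interior estimates on the disc, $\chi$ and its gradient along the fibres are bounded by absolute constants too. Differentiation gives $\alpha_{\bar t}+\bar\alpha\alpha_{\bar z}=-\chi_{\bar z}/\phi_{z\bar z}$.

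Away from the ramification points of $C^\circ\to B^\circ$, consider the section
\[w=(dz/dt-\alpha)\,\partial_z\otimes dt\]
of $T_{X/B}\otimes K_B$. We have $w_{\bar t}=\chi_{\bar z}/\phi_{z\bar z}-A\bar w$. So for an absolute constant $c_1$,
\begin{equation}\label{vekua}
|\bar\partial w|\le c_1(1+|w|),\qquad\omega|_{C^\circ}\le c_1(1+|w|^2)\,\sigma .
\end{equation}

Near the punctures of $C^\circ$, $|w|$ is at most an absolute constant $r_0$. Indeed, there $C^\circ$ gives a section over a hyperbolic disc of radius $1$. Lift it to the Bers fibre space, normalized so that the given point is the centre of the unit disc and all fibres lie in $|z|\le2$. Cauchy's estimate bounds $dz/dt$. It also bounds $\alpha$, which is the velocity of the Ahlfors--Weill motion. See \cite{Nag} for these constructions.

Let $\vartheta$ be the pull-back by $w$ of the global angular form, normalized to have integral $1$ on circles. Thus $d\vartheta=\omega-\sigma$. Let $\beta$ be a smooth nondecreasing function of $|w|$, equal to $0$ for $|w|\le r_0$ and to $1$ for $|w|\ge2r_0$. The form $\beta\vartheta$ vanishes near the punctures. At a ramification point of index $e$, the section $w$ is smooth or has a pole of order less than $e$. By the theorems of Stokes and Riemann--Hurwitz, $\int d(\beta\vartheta)\le2g+O(k)$. Now
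\[\omega=d(\beta\vartheta)-d\beta\wedge\vartheta+\beta\sigma+(1-\beta)\omega .\]
The form $d\beta\wedge\vartheta$ is a bounded nonnegative multiple of $(|\nabla^{1,0}w|^2-|\bar\partial w|^2)\sigma$, supported where $|w|\le2r_0$. By \eqref{vekua}, each of the last three terms is at most a constant times $\sigma$. Integrating gives $m\le2g+O(k)$. Finally $N\le m-2g+2$.
\end{proof}

Write the block of $x$ as $D=x_1+\dots+x_d$, with $x_1=x$.

\begin{lem}\label{curveW}
The $x_i$ are conjugates of $x$ over $\KK$. The point $z=(x_1,\dots,x_d)$ lies on a $\KK$-irreducible curve $W\subset X_\eta^d$ of bounded degree.
\end{lem}
\begin{proof}
If a component $\Gamma$ does not map into the diagonal of $B\times B$, the Hodge index theorem on $B\times B$ gives $e(\Gamma)=O(k)=o(m)$. So good components lie in $X\times_BX$, and $\tilde C\to B$ factors through $C_0$.

Apply Lemma \ref{aux} with $a=l/k$, so that $P\cdot F\le2h-2+l$. A general mobile member restricts to an effective $\QQ$-divisor of bounded degree on $X_\eta^2$. It has multiplicity at least $c/2$ at the points of a good $\Gamma$, of which there are at least $k$. So it has a $\KK$-irreducible component with multiplicity $\mu\ge1$ at these points and degree $O(\mu)$. Adjunction gives $k\mu(\mu-1)=O(\mu^2)$. Hence $\mu=1$, and this component has bounded degree. It is finite over both factors, since $k\to\infty$. Each $x_i$ is joined to $x_1$ by a chain of good pairs, so a fibre product of such curves contains $z$.
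\end{proof}

As $z$ has unbounded degree, $W$ is the only irreducible curve of bounded degree through it. So $W$ is stable under the transitive group of permutations given by the monodromy of $\tilde C\to C_0$. The projections $p_i$ from the normalization of $W$ to $X_\eta$ therefore have a common bounded degree $Q$. Define
\[\Phi=\sum_i p_{i*}\,p_1^*\in\operatorname{End}\operatorname{Jac}(X_\eta).\]
It has bounded Rosati norm, so it lies in a family of finite type.

Let $\langle\,,\rangle$ and $|\cdot|$ be the N\'eron--Tate pairing and seminorm, normalized as minus the intersection pairing. If a $\QQ$-divisor $E$ of degree zero extends to $\mathcal E$ on a regular model over a cover of $B$ of degree $n$, then $|E|^2\le-\mathcal E^2/n$. Equality holds when $\mathcal E$ is orthogonal to all vertical curves. For a divisor $E$ put $\hat E=E-\frac{\deg E}{2h-2}K$. Put
\[u=\hat C/k,\qquad\xi=\hat x-u .\]
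Thus $u$ is the mean of the conjugates of $\hat x$, and $\xi$ is orthogonal to all $\KK$-rational classes. Let $\lambda$ be the height on $X_\eta^2$ attached to the diagonal. Mumford's identities \cite{Mum} read
\begin{equation}\label{mum}
|\hat y|^2=\frac h{h-1}h_K(y)+O(1),\qquad\lambda(y,y')=\frac{|\hat y|^2+|\hat y'|^2}{2h}-\langle\hat y,\hat y'\rangle+O(1).
\end{equation}
The divisor $C/k-K_{X/B}/(2h-2)$ has bounded degree on each vertical curve, and $N=O(k)$. Computing its square gives
\begin{equation}\label{normu}
|u|^2=\frac H{h-1}+O(1).
\end{equation}
For a good pair $(y,y')$ of conjugates of $x$, the inequality $e(\Gamma)\ge\theta m$ gives
\begin{equation}\label{close}
\lambda(y,y')\ge\theta H/\gamma-O(1).
\end{equation}

\begin{lem}\label{block}
$|\hat D-du|^2=o(H)$.
\end{lem}
\begin{proof}
Let $X_0$ be the minimal resolution of the normalization of $X\times_BC_0$, with projection $p$ to $X$. The closure $\bar D\subset X_0$ of $D$ is birational to $C$, and $p^*K_{X/B}-K_{X_0/C_0}$ is effective and vertical. By adjunction, Lemma \ref{height} and \eqref{g0},
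\[\bar D^2\ge2g-m-O(k)-2d\,g(C_0)\ge-o(m).\]
Also $(\bar D-\frac dkp^*C)^2=\bar D^2+\frac dkN\ge\bar D^2$. Divide by $\deg(C_0/B)=k/d$.
\end{proof}

\begin{lem}\label{phi}
$|\Phi\xi|^2=o(H)$.
\end{lem}
\begin{proof}
The function $q(y_1,\dots,y_d)=\langle\sum\hat y_i,\Phi\hat y_1\rangle$ is a Weil height on $X_\eta^d$. Choose, in a family of finite type, a model of $X_\eta^d$ in $\PP^r\times B$ which maps to $X$ by each projection, and on which $q$ is the height of a difference of ample $\QQ$-divisors. Let $\Sigma$ be the minimal resolution of the normalization of the closure of $W$.

We first show the following. If a point of $W$ has degree at least $k$ and $O(k)$, and height $O(H)$, then its closure $\zeta\subset\Sigma$ satisfies
\begin{equation}\label{zeta}
\zeta^2\ge-O(Hk).
\end{equation}
A general projection maps the closure of $W$ finitely and birationally onto a hypersurface in $\PP^2\times B$, of bounded degree over $\KK$. Its equation is determined by linear conditions at boundedly many conjugates of $z$, so it has height $O(H)$. The class $K_\Sigma$ is the pull-back of the dualizing sheaf of this hypersurface, minus an effective divisor whose horizontal part has bounded degree. Hence $K_\Sigma\cdot\zeta\le O(Hk)$, and adjunction gives \eqref{zeta}.

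For a class $Y$ on $\Sigma$ with $Y\cdot F>0$, put $[Y]=Y/(Y\cdot F)$. By the Hodge index theorem, the square root of $-([Y]-[Y'])^2$ is a pseudo-distance. Let $\zeta$ be as above, with $p_i(\zeta)=C$. Then $p_i^*C\cdot\zeta<0$, $\zeta^2<0$ and $(p_i^*C)^2=-QN$. So \eqref{zeta} shows that $\zeta$ is at distance $O(\sqrt{H/k})=o(\sqrt H)$ from $p_i^*C$.

Apply this to the closure $\zeta_0$ of $z$, for each $i$. We find that $p_1^*C$ and $p_i^*C$ are at distance $o(\sqrt H)$. Push their difference forward by $p_i$, using the inequality $(p_{i*}E)^2\ge QE^2$, and sum over $i$. The class $u'=\bigl(\sum_ip_{i*}p_1^*C\bigr)^{\wedge}/k$ then satisfies
\begin{equation}\label{mean}
|u'-Qdu|=o(\sqrt H).
\end{equation}

Let $Y$ be the pull-back of one of our ample classes. It is at distance $O(\sqrt H)$ from $\zeta_0$, hence from $p_1^*C$. So $Y\cdot p_1^*C=O(Hk)$, and every point $z'\in W$ over $x$ has height $O(H)$. The closure $\zeta'$ of $z'$ is therefore also at distance $o(\sqrt H)$ from $p_1^*C$, and so from $\zeta_0$. The Cauchy--Schwarz inequality and \eqref{zeta} give $[Y]\cdot([\zeta']-[\zeta_0])=o(H)$. Thus $q(z')=q(z)+o(H)$.

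By Lemma \ref{block}, $q(z)=d\langle u,\Phi u\rangle+o(H)$. On the other hand, summing over the $Q$ points $z'$ and using \eqref{mean},
\[\sum q(z')=\langle\Phi\xi+u',\Phi\xi+\Phi u\rangle=|\Phi\xi|^2+Qd\langle u,\Phi u\rangle+o(H).\]
Comparing the two expressions proves the lemma.
\end{proof}

\begin{lem}\label{pencil}
If $\Phi=0$, there is a $\KK$-morphism $\pi:X_\eta\to\PP^1$ of degree $d$ which has $D$ as a fibre.
\end{lem}
\begin{proof}
By symmetry, $d\Phi=(\sum p_{i*})(\sum p_i^*)$. Since the two factors are adjoint, $\sum p_{i*}=0$ on the Jacobian of the normalization of $W$. So the class of $y_1+\dots+y_d$ is constant on each of the boundedly many geometric components of $W$. Hence two distinct conjugates $D_1,D_2$ of $D$ are linearly equivalent. Let $\psi\in\bar\KK(X_\eta)$ have divisor $D_1-D_2$.

Consider the projective variety of all $(E_1,E_2,y,y')$, where $E_1,E_2\in X_\eta^d$ have linearly equivalent sums. By the seesaw principle, the divisors $[y\in E_1]+[y'\in E_2]$ and $[y'\in E_1]+[y\in E_2]$ are cut out by two sections of one line bundle, which agree along $y=y'$. The difference of these sections vanishes along $y=y'$. It is nonzero at $(D_1,D_2,y,y')$ if $\psi(y)\ne\psi(y')$. In that case
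\[\lambda(y,y')\le\sum_{y_1\in D_1}\lambda(y,y_1)+\sum_{y_2\in D_2}\lambda(y',y_2)+O(1).\]
For conjugates $y,y'$ of $x$, each of the two sums equals $d|\hat x|^2/h-d|u|^2+o(H)$, by \eqref{mum} and Lemma \ref{block}. This is $o(H)$ by \eqref{normu}.

So \eqref{close} forces $\psi(y)=\psi(y')$ for all good pairs. Every conjugate of $D$ is therefore a fibre of $\psi$. The pencil is then Galois invariant, and by Tsen's theorem it defines a map to $\PP^1_\KK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{descent} in Case II]
\emph{Suppose that $\Phi\ne0$.} Take sections of a symmetric very ample bundle on the Jacobian which vanish together only at the origin. Pull them back by $(y,y')\mapsto\Phi(y-y')$. They vanish on the diagonal, so
\[\lambda(y,y')\le O(|\Phi(y-y')|^2+1)\quad\text{unless}\quad\Phi(y-y')=0 .\]
By Lemma \ref{phi} and \eqref{close}, $\Phi(y-y')=0$ for good pairs.

The map $y\mapsto\Phi((2h-2)y-K)$ thus gives a dominant rational map $X\dashrightarrow Y$ to a surface, under which the image of $C$ is dominated by $C_0$. This map lies in a family of finite type. So its Galois closure has a smooth model $V\to X$ of bounded degree with $\tau(V)$ bounded. Let $C_V$ be a curve over $C$, and $G$ its stabilizer in the Galois group. Then $C_V/G$ is birational to the image of $C$ in $Y$. Lemmas \ref{cover} and \ref{quotient} finish the proof.

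\emph{Suppose that $\Phi=0$,} and take $\pi$ from Lemma \ref{pencil}. This map need not lie in a family of finite type, so we construct a model of its target directly.

Choose a Galois cover $B_1\to B$ and a smooth model $X_1\to X$ of the base change, in a family of finite type, such that each fibre has a component $\Theta_0$ of multiplicity one. The valuation of $\Theta_0$ restricts to that of the fibre of a local $\PP^1$-bundle. So $\PP^1_{\CC(B_1)}$ has a model $Y_0$ which is a $\PP^1$-bundle, such that $\pi$ maps each $\Theta_0$ onto a fibre. Let $\Theta_j$, $j\ne0$, be the remaining components of the fibres. Let $Y_1\to Y_0$ be the minimal sequence of blow-ups such that $X_1\dashrightarrow Y_1$ contracts no $\Theta_j$.

We claim that $\rho(Y_1)$ is bounded. The intersection matrix of the $\Theta_j$ is bounded and negative definite. So there is a combination $Z$ of them, with bounded integer coefficients, such that $Z\cdot\Theta_j>0$ for all $j\ne0$. Resolve the rational map by morphisms $p:X_2\to X_1$ and $\pi:X_2\to Y_1$. The divisor $A=\pi_*p^*Z$ is vertical, so
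\[A\equiv nF-\sum e_iE_i,\]
where the $E_i$ are the total exceptional divisors and the $e_i$ are integers. By the Hodge index theorem, $\sum e_i^2=-A^2\le-dZ^2$, which is bounded.

For a prime exceptional curve $E$, the divisor $p_*\pi^*E$ is an effective combination of the $\Theta_j$, $j\ne0$. So $A\cdot E\ge0$, with strict inequality if $E$ is the image of some $\Theta_j$. By minimality each $E_i$ contains such an image. Hence $e_i=A\cdot E_i\ge1$, and the claim follows.

Let $C_1\subset X_1$ be the horizontal part of the pull-back of $C$, and $C_2\subset Y_1$ its image. Since $D$ is a reduced fibre of $\pi$ and no curve of $X_1$ is contracted, $p_*\pi^*C_2=C_1$. Therefore
\[dC_2^2\le C_1^2\le-N .\]
One of the boundedly many components $C_3$ of $C_2$ has $C_3^2\to-\infty$. Its degree over $B_1$ tends to infinity, so $h^0(-K_{Y_1})=0$ by Lemma \ref{anti}. Thus $(Y_1,C_3)$ is bad. The stabilizer $G$ of $C_3$ in $\operatorname{Gal}(B_1/B)$ acts birationally on $Y_1$, and $C_3/G$ is birational to $C_0$. Lemma \ref{quotient} finishes the proof.
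\end{proof}

\begin{cor}\label{integral}
Theorem \ref{main} holds for integral curves.
\end{cor}
\begin{proof}
If $h^0(-K_X)>0$, use Lemma \ref{anti}. If the uniform bound failed for surfaces with $h^0(-K_X)=0$, there would be a bad sequence of constant gonality. Choosing this gonality minimal contradicts Theorem \ref{descent}.
\end{proof}

\section{Reduced curves}

The reduction to integral curves is that of \cite{Bau1} and \cite{Hao}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $b\ge0$ be the constant of Corollary \ref{integral}. Let $C=C^++\sum_{i=1}^ra_iE_i$ be the Zariski decomposition of the reduced curve $C$. The $E_i$ are components of $C$, and $0<a_i\le1$. Their intersection matrix is negative definite, so $r<\rho(X)$. Hence
\[C^2\ge\Bigl(\sum a_iE_i\Bigr)^2\ge\sum a_i^2E_i^2\ge-(\rho(X)-1)\,b .\]
Since $\rho(X)\le\tau(X)$, the uniform statement follows as well.
\end{proof}

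\begin{proof}[Proof of Corollary \ref{coro}]
(1) Here $\tau(X)=r+1$, so we may assume $h^0(-K_X)>0$. By Lemma \ref{anti}, an integral curve with $C^2<-2$ is exceptional over $\PP^2$, or is the strict transform of a curve of degree at most $3$. In both cases $C^2\ge-4r$. Pass to reduced curves as above.

(2) Let $\hat X$ be the blow-up at $x$, and $\mu=\mult_xC$. The strict transform of $C$ has square $C^2-\mu^2$. This is bounded below independently of $x$. If $h^0(-K_{\hat X})=0$, this is Theorem \ref{main}. Otherwise, either the square is at least $-2$, or $C$ is a component of a member of $|-K_X|$ and so lies in a bounded family. Write $C^2-\mu^2\ge-b$ with $b\ge0$. As in \cite{Bau2}, the Hodge index theorem gives $\mu^2\le(A\cdot C)^2+b\le(b+1)(A\cdot C)^2$.
\end{proof}

\end{document}
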